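\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\BC}{\mathcal{BC}}
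\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}

\title{Mod $p$ Poincar\'e duality for admissible period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the admissible locus of every basic local Shimura datum, that is, the image of the period map, satisfies Poincar\'e duality with $\F_p$-coefficients. More generally, every Newton stratum of the flag variety satisfies primitive comparison with compact support in the sense of Pignon-Ywanne, and so do the sheaves attached to principal series representations. The main tool is a primitive comparison theorem for the product of a spatial diamond with a geometric point, modulo partial Frobenius. Primitive comparison can fail for non-basic data, and the cohomology can be infinite dimensional even when the weakly admissible locus is projective.
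\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $K$ be a finite extension of $\breve\Q_p$, let $C$ be the completion of an algebraic closure of $K$, and put $\Gamma_K=\Gal(\overline K/K)$. Poincar\'e duality with $\F_p$-coefficients holds for smooth proper rigid varieties over $C$ \cite{Man,Zav} and for their Zariski open subsets \cite{LRZ}, but not for the open disc.

Pignon-Ywanne found a sufficient condition. Let $X$ be partially proper over $C$ and let $\cL$ be an \'etale sheaf of $\F_p$-vector spaces on $X$. The pair $(X,\cL)$ satisfies \emph{primitive comparison with compact support} if
\begin{equation}\tag{PC}
H^i_c(X,\cL)\otimes_{\F_p}\cO_C/p\longrightarrow H^i_c(X,\cL\otimes_{\F_p}\cO_X^+/p)
\end{equation}
is an almost isomorphism for all $i$. If moreover $X$ is a smooth rigid variety of pure dimension $d$ and $\cL$ is overconvergent, then there are natural isomorphisms
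\begin{equation}\tag{PD}
\Ext^i_X(\cL,\F_p(d))\cong\Hom_{\F_p}\big(H_c^{2d-i}(X,\cL),\F_p\big).
\end{equation}
This is \cite[Thm.~1.1.1]{PY}, in the derived form given by \cite[Thm.~2.4.1 and Prop.~4.0.1]{PY}. The same paper verifies (PC) for the weakly admissible period domains $\sF^{wa}$ of \cite{RZ}, for quasi-split groups and basic isocrystals.

Local Shimura varieties, however, are coverings of a smaller open set, the \emph{admissible locus} $\sF^a\subset\sF^{wa}$. For basic data, the two coincide only in the fully Hodge--Newton decomposable cases \cite{CFS}. For $\GL_n$, these are the projective spaces and the Grassmannian of planes in $4$-space. The arguments of \cite{CDHN,PY} rest on the fact that the complement of $\sF^{wa}$ is a profinite union of Schubert varieties. The set $\sF^{wa}\setminus\sF^a$ has no classical point, so they do not apply to $\sF^a$, whose cohomology is left open in \cite[Rk.~1.5]{CDHN}.

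Let $G$ be a connected reductive group over $\Q_p$, let $\{\mu\}$ be a conjugacy class of minuscule cocharacters, and let $b\in G(\breve\Q_p)$, with $\sigma$-centralizer $J_b$. Choose $K$ so that $G_K$ is split. Let $\sF$ be the flag variety of $(G,\{\mu\})$ over $K$, and $d$ its dimension. A point $x$ of $\sF$ defines a modification $\cE_x$ of the $G$-bundle $\cE_b$ on the Fargues--Fontaine curve. For $c\in B(G)$, the \emph{Newton stratum} $\sF^c$ is the locally closed subdiamond on which $\cE_x$ has class $c$. The admissible locus is the open stratum $\sF^a=\sF^1$. Our main result is the following.

\begin{thm}[cf.~\ref{ss:main}]\label{main}
Assume that $b$ is basic. Then for every $c\in B(G)$, the pair $(\sF^c_C,\F_p)$ satisfies primitive comparison with compact support.

Moreover, every irreducible $\Gamma_K$-subquotient of $H_c^*(\sF^c_C,\F_p)$ is a Tate twist $\F_p(-l)$ with $0\le l\le d$.
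\end{thm}

There is no condition on $G$ or on $p$.

\begin{corro}\label{duality}
Assume that $b$ is basic. For all $i$, there is a natural $J_b(\Q_p)\times\Gamma_K$-equivariant isomorphism
\[
H^i(\sF^a_C,\F_p(d))\cong\Hom_{\F_p}\big(H_c^{2d-i}(\sF^a_C,\F_p),\F_p\big).
\]
The same holds for every open union of Newton strata.
\end{corro}

The local Shimura variety at infinite level is a $G(\Q_p)$-torsor $\cM\to\sF^a$. So a smooth mod $p$ representation $\pi$ of $G(\Q_p)$ defines an overconvergent sheaf $\cL_\pi$ on $\sF^a$. In the Lubin--Tate case $\sF^a$ is projective, and $\pi\mapsto H^*(\sF^a_C,\cL_\pi)$ is Scholze's functor, for which primitive comparison and duality are known when $\pi$ is admissible \cite{SchLT,HM}. We treat principal series for all basic data with $G$ quasi-split.

\begin{thm}[cf.~\ref{ss:ps}]\label{ps}
Assume that $G$ is quasi-split and $b$ is basic. Let $P_0$ be a parabolic subgroup of $G$ and $A$ its maximal torus quotient. Let $\chi:A(\Q_p)\to\F^\times$ be a smooth character, where $\F$ is a finite field of characteristic $p$, and let $\pi=\Ind_{P_0(\Q_p)}^{G(\Q_p)}\chi$.

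Then $(\sF^a_C,\cL_\pi)$ satisfies \textup{(PC)}, hence \textup{(PD)}. Every irreducible $\Gamma_K$-subquotient of $H_c^*(\sF^a_C,\cL_\pi)$ is a character $\chi_\lambda(-l)$, where $\lambda$ is a Weyl conjugate of $\mu$ and $0\le l\le d$.
\end{thm}

Here $\chi_\lambda$ is the composite of $\chi$ with the monodromy of the zero-dimensional local Shimura variety of $(A,\lambda)$, see \ref{ss:H}.

Two examples show that $\sF^a$ does not behave like $\sF^{wa}$, and that the hypothesis on $b$ is needed. The first datum is the one in which Hartl observed that $\sF^a\neq\sF^{wa}$ \cite{Har}.

\begin{pro}[cf.~\ref{ex1} and \ref{ex2}]\label{examples}
Let $G=\GL_5$ and $\mu=(1,1,0,0,0)$.
\begin{enumerate}
\item If $\cE_b=\cO(2/5)$, then $\sF^{wa}=\sF$, but $H^2_c(\sF^a_C,\F_p)$ is infinite dimensional.
\item If $\cE_b=\cO(1/2)\oplus\cO(1/3)$, then $(\sF^a_C,\F_p)$ does not satisfy \textup{(PC)}.
\end{enumerate}
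\end{pro}

In (1) the group $J_b(\Q_p)$ is compact modulo its centre. So the cohomology of $\sF^a$ is not built from finitely many generalized Steinberg representations, as that of $\sF^{wa}$ is \cite{CDHN}. We do not determine it as a representation of $J_b(\Q_p)$, and we do not prove that it is admissible.

\subsection{The proof of the main result}

The non-basic Newton strata are diamonds which are in general far from rigid varieties, so Scholze's primitive comparison theorem is not enough. We use a second source of primitive comparison, which requires no finite type hypothesis.

\begin{thm}[cf.~\ref{drinfeld}]\label{drinfeldintro}
Let $S$ be a spatial diamond over $\F_q$, with $q$-Frobenius $\varphi$, and let $Y_S=(S\times_{\F_q}\Spd C)/(\varphi\times1)^\Z$. Then $H^i(Y_S,\F_p)=H^i(S,\F_p)$, and
\[
H^i(Y_S,\F_p)\otimes\cO_C/p\longrightarrow H^i(Y_S,\cO^+/p)
\]
is an almost isomorphism for all $i$.
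\end{thm}

This is a form of Drinfeld's lemma with $\cO^+/p$-coefficients. For the versions concerning fundamental groups and $\ell$-adic sheaves, see \cite[Lecture~16]{SW}, \cite{CKZ} and \cite[IV.7]{FS}. It is also an integral analogue of the computation of the cohomology of the structure sheaf of the Fargues--Fontaine curve.

On the Banach--Colmez space of $\cO(m)$, Frobenius is multiplication by a power of $p$. So Theorem~\ref{drinfeldintro} applies to projectivizations of such spaces, and then to the space of maps from the Fargues--Fontaine curve to a projective variety over $\Q_p$. When $b$ is basic, the parabolic reductions of $\cE_b$ form such a mapping space.

To reach the Newton strata we count pairs consisting of a point $x$ and a parabolic reduction of $\cE_x$ in two ways. Transferring the reduction to $\cE_b$ cuts the space of pairs into bundles of Schubert cells over a mapping space, and these satisfy (PC). On the other hand, the space of pairs is stratified by the class of the Levi bundle, and each non-basic stratum is a space of the same kind for a smaller parabolic. We conclude by induction.

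The geometry in this last step is known. It is the Harder--Narasimhan recursion, used by Kottwitz and Rapoport for the Euler characteristic of $\sF^{wa}$ (see \cite{DOR}). The transfer of reductions appears in \cite{CFS}, and it underlies the compatibility of geometric Eisenstein series with Hecke operators \cite{BG,Ham}.

\subsection{Outline of the paper}

Section~\ref{s:formal} collects permanence properties of (PC). Section~\ref{s:drinfeld} proves Theorem~\ref{drinfeldintro} and applies it to mapping spaces. Section~\ref{s:red} introduces the spaces of parabolic reductions, and Section~\ref{s:proof} carries out the induction. The examples are in Section~\ref{s:ex}.

\subsection{Conventions and notations}

We put $k=\overline\F_p$ and fix $t\in C^\flat$ with $|t^\sharp|=|p|$, so that $\cO^+/p=\cO^{\flat+}/t$ on diamonds over $C$. On locally spatial diamonds this is an \'etale sheaf, compatible with quasi-pro-\'etale pullback \cite[\S2.1]{PY}. Cohomology is \'etale cohomology. We often use that the cohomology of a cofiltered limit of spatial diamonds is the colimit of the cohomologies \cite[Prop.~14.9]{ECD}. In particular, the stalks of a qcqs pushforward at a geometric point $\Spa(L,L^+)$ are the cohomology groups of the fibre over $\Spa(L,L^+)$.

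For $S$ perfectoid of characteristic $p$, we write $\cX_S$ for the relative Fargues--Fontaine curve. For a vector bundle $\cE$, the v-sheaf $\BC(\cE)$ is $S\mapsto H^0(\cX_S,\cE)$. A map $S\to\Spd K$ gives a divisor $\infty=S^\sharp\subset\cX_S$, with local equation $\xi$. A modification at $\infty$ has \emph{type $\mu$} if, in suitable local trivializations over $B_{\mathrm{dR}}^+$, the new lattice is $\mu(\xi)$ times the old one. Some authors use $\mu^{-1}$ here.

\section{Permanence properties of primitive comparison}\label{s:formal}

\subsection{Cohomology with compact support}

A \emph{space} is a locally spatial diamond which is partially proper over $\Spd C$. A \emph{subspace} is a difference of two open subsets that are stable under specialization. It underlies a subdiamond \cite[Lemma~3.1.3]{PY}, which is again a space. A \emph{finite stratification} is the set of successive differences of a finite filtration by closed subspaces.

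Let $R\Gamma_c(X,-)$ be the derived functor of sections with quasicompact support. For rigid varieties this is Huber's definition, which is the one used in \cite{PY}. Proper base change fails for $p$-torsion sheaves, and we only use the following properties.

\begin{lemma}\label{support}
Let $X$ be a space and $\cL$ an abelian \'etale sheaf on $X$.
\begin{enumerate}
\item If $Z$ is a closed subspace with complement $U$, there is an exact triangle $R\Gamma_c(U,\cL)\to R\Gamma_c(X,\cL)\to R\Gamma_c(Z,\cL)$.
\item If $X$ is a filtered union of open subspaces $U_n$, then $H^i_c(X,\cL)=\varinjlim H^i_c(U_n,\cL)$.
\item If $g:X\to X'$ is a proper map of spaces, then $R\Gamma_c(X,\cL)=R\Gamma_c(X',Rg_*\cL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $|X|$ is taut \cite[Prop.~18.10]{ECD}. Let $\beta:|X|\to X^B$ be its maximal Hausdorff quotient. By the topological arguments of \cite[\S8.1]{Hub}, $X^B$ is locally compact, preimages of compact sets are quasicompact, and every neighbourhood of a fibre $\beta^{-1}(x)$ contains the preimage of a neighbourhood of $x$. Subspaces are the preimages of locally closed subsets.

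It follows that $R\Gamma_c(X,\cL)=R\Gamma_c(X^B,R\beta_*\cL)$. The fibre $\beta^{-1}(x)$ is the intersection of its quasicompact open neighbourhoods, so the stalk of $R\beta_*\cL$ at $x$ is $R\Gamma(\beta^{-1}(x),\cL)$. Hence $R\beta_*$ commutes with restriction to subspaces. The three assertions now follow from their analogues for locally compact spaces.
\end{proof}

\subsection{Good pairs}

Suppose that a space $X$ and a sheaf $\cL$ of $\F$-vector spaces on it come by base change from $K$. We call \emph{constituents} of $(X,\cL)$ the irreducible subquotients of the $\F[\Gamma_K]$-module $H^*_c(X,\cL)$.

\begin{defi}
Let $\Sigma$ be a set of characters $\Gamma_K\to\F^\times$. The pair $(X,\cL)$ is \emph{$\Sigma$-good} if it satisfies (PC) and its constituents belong to $\Sigma$.
\end{defi}

When $\Sigma$ and $\cL$ are understood, we say that $X$ is good. In the next lemma, all subspaces are defined over $K$.

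\begin{lemma}\label{perm}
\begin{enumerate}
\item Let $Z\subset X$ be a closed subspace. If two of $X$, $Z$, $X\setminus Z$ are good, so is the third. In particular, a space with a finite stratification by good subspaces is good.
\item A filtered union of good open subspaces is good.
\item A disjoint union of spaces is good if and only if each of them is.
\end{enumerate}
The same statements hold for \textup{(PC)} alone, for arbitrary subspaces.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{support} to $\cL$ and to $\cL\otimes\cO^+/p$. Almost zero modules are stable under subquotients, extensions and filtered colimits. So are the $\F[\Gamma_K]$-modules whose irreducible subquotients lie in $\Sigma$.
\end{proof}

\subsection{Bundles of Schubert cells}

Let $P$ be a parabolic subgroup of $G_K$. Let $X$ be a space with a map $e:X\to G/P$, both defined over $K$. For a $P$-stable subvariety $D\subset\sF$, let $X_D\subset\sF_C\times_C X$ be the subspace of pairs $(x,y)$ with $x\in e(y)D$.

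\begin{lemma}\label{schubert}
Let $O\subset\sF$ be a $P$-orbit and let $\cG$ be a local system on $X$, defined over $K$, such that $(X,\cG)$ satisfies \textup{(PC)}. Then $(X_O,\cG)$ satisfies \textup{(PC)}. Its constituents are of the form $\rho(-l)$, where $\rho$ is a constituent of $(X,\cG)$ and $0\le l\le d$.
\end{lemma}

\begin{proof}
By Lemma~\ref{support}(1), we may replace $O$ by a closed $P$-stable subvariety $D$. Then $g:X_D\to X$ is proper. We compute the stalks of $Rg_*\F_p$ and $Rg_*(\cO^+/p)$ at a geometric point $\Spa(C',C'^+)$ of $X$.

Let $j$ be the inclusion of the fibre over $\Spa(C',\cO_{C'})$ in the fibre over $\Spa(C',C'^+)$. The preimage under $j$ of a geometric point $\Spa(L,L^+)$ is $\Spa(L,L^+\cO_{C'})$. So $\F_p\to Rj_*\F_p$ is an isomorphism and $\cO^+/p\to Rj_*(\cO^+/p)$ is an almost isomorphism. We may therefore take $C'^+=\cO_{C'}$. The fibre is then the projective variety $\gamma D_{C'}$, for some $\gamma\in G(C')$. By the primitive comparison theorem for proper rigid varieties \cite[Thm.~3.17]{Survey}, the map
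\[
R^ig_*\F_p\otimes\cO^+_X/p\longrightarrow R^ig_*(\cO^+/p)
\]
is an almost isomorphism.

Consider the restriction map from the constant sheaf $H^i(\sF_C,\F_p)$ to $R^ig_*\F_p$. By comparison with algebraic \'etale cohomology \cite[Thm.~3.7.2]{Hub}, its stalk is $H^i(\sF_{C'},\F_p)\to H^i(\gamma D_{C'},\F_p)$. This is surjective, since $D$ is a union of Bruhat cells. Its kernel does not depend on $\gamma$, since $G$ is connected. So $R^ig_*\F_p$ is the constant sheaf $H^i(D_C,\F_p)$, compatibly with $\Gamma_K$. It vanishes for odd $i$ and is a sum of copies of $\F_p(-l)$ for $i=2l$. We conclude by comparing the Leray spectral sequences of $g^*\cG$ and $g^*\cG\otimes\cO^+/p$, given by Lemma~\ref{support}(3).
\end{proof}

\section{Drinfeld's lemma and primitive comparison}\label{s:drinfeld}

\subsection{The statement}

Let $\F_q\subset k$, and let $S$ be a spatial diamond over $\F_q$. We write $\varphi$ for the absolute $q$-Frobenius of $S$, and also for the automorphism $\varphi\times1$ of $S\times_{\F_q}\Spd C$. Let $Y_S$ be the quotient of this product by $\varphi^\Z$.

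Suppose first that $S$ is affinoid perfectoid, with pseudo-uniformizer $x$. The product is a perfectoid space, exhausted by the affinoid perfectoids
\[
U_{[a,a']}=\{|t|^{a'}\le|x|\le|t|^a\},\qquad 0<a\le a'\text{ rational},
\]
and $\varphi(U_I)=U_{qI}$. So $Y_S$ is the qcqs perfectoid space obtained from $U_{[1,q]}$ by gluing $U_{[1,1]}$ to $U_{[q,q]}$.

In general, there is a universally open quasi-pro-\'etale surjection $S'\to S$ with $S'$ strictly totally disconnected \cite[Prop.~11.24]{ECD}. On the qcqs perfectoid space $S''=S'\times_SS'$, the ratio of the valuations of the two pullbacks of a pseudo-uniformizer is bounded. Hence $\varphi^\Z$ acts freely on $S\times\Spd C$, and $Y_S=Y_{S'}/Y_{S''}$. By the converse part of the same proposition, $Y_S$ is a spatial diamond.

The functor $U\mapsto Y_U$ defines a morphism of \'etale sites $\tau$ from $Y_S$ to $S$. For a sheaf $\cG$ on $S$, the sheaf $\tau^*\cG$ is the descent of the pullback of $\cG$ to $S\times\Spd C$ along the canonical isomorphism $\varphi^*\cG\cong\cG$.

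\begin{thm}\label{drinfeld}
Let $\cG$ be an overconvergent sheaf of $\F_p$-vector spaces on $S$. Then $R\Gamma(S,\cG)\to R\Gamma(Y_S,\tau^*\cG)$ is an isomorphism, and
\[
R\Gamma(S,\cG)\otimes_{\F_p}\cO_C/p\longrightarrow R\Gamma(Y_S,\tau^*\cG\otimes\cO^+/p)
\]
is an almost isomorphism.
\end{thm}

Cohomology on a spatial diamond commutes with direct sums. So it suffices to show that $\cG\to R\tau_*\tau^*\cG$ is an isomorphism and that $\cG\otimes\cO_C/p\to R\tau_*(\tau^*\cG\otimes\cO^+/p)$ is an almost isomorphism. The stalk of $R\tau_*$ at a geometric point $\bar s=\Spa(L,L^+)$ is $R\Gamma(Y_{\bar s},-)$, and $\cG$ is constant on $\bar s$. The theorem therefore follows from Proposition~\ref{twopoints}.

\subsection{The product of two geometric points}

\begin{pro}\label{twopoints}
Let $S=\Spa(L,L^+)$, with $L$ algebraically closed. Then $\cO_C/p\to R\Gamma(Y_S,\cO^+/p)$ is an almost isomorphism, and $R\Gamma(Y_S,\F_p)=\F_p$.
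\end{pro}

\begin{proof}
Normalize the real valuations of $L$ and $C^\flat$ by $v(x)=v(t)=1$, and put $R=L\otimes_{\F_q}C^\flat$. The space $U_I$ is the base change of a perfectoid annulus over $C^\flat$ along $\F_q(\!(x^{1/p^\infty})\!)\to L$. So $R$ has dense image in $\cO^\flat(U_I)$.

\emph{Step 1: the spectral valuation.} Call a family $(c_i)$ of nonzero elements of $C^\flat$ orthogonal if $v(\sum a_ic_i)=\min_{a_i\ne0}v(c_i)$ for all $a_i\in\F_q$. Every finite dimensional $\F_q$-subspace of $C^\flat$ has an orthogonal basis, namely any basis adapted to the filtration defined by $v$. For $s>0$, let $v_s$ be the tensor product of $sv$ on $L$ and $v$ on $C^\flat$. For $(c_i)$ orthogonal, it is given by
\begin{equation}\label{gauss}
v_s\Big(\sum l_i\otimes c_i\Big)=\min_i\big(sv(l_i)+v(c_i)\big).
\end{equation}
The family $(c_i^q)$ is again orthogonal, so $v_s(f^q)=qv_s(f)$. Thus the submultiplicative norm defined by $v_s$ equals its spectral radius. By \cite[Thm.~1.3.1]{Ber}, $v_s$ is the infimum of the real valuations of $R$ extending $sv$ and $v$. As $s$ runs through $I$, these valuations are the rank one points of $U_I$. Hence the spectral valuation of $U_I$ on $R$ is $v_I=\min_{s\in I}v_s$.

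\emph{Step 2: a two-term complex.} For real $w$, put $R_I^{\ge w}=\{f\in R: v_I(f)\ge w\}$, and consider the complex in degrees $0$ and $1$
\[
\cK^{\ge w}=\Big[R^{\ge w}_{[1,q]}\xrightarrow{\ \varphi^*-1\ }R^{\ge w}_{[1,1]}\Big],\qquad\varphi^*(l\otimes c)=l^q\otimes c.
\]
By density and the almost acyclicity of affinoid perfectoids, $R\Gamma(U_I,\cO^+/p)$ is almost isomorphic to $R_I^{\ge0}/R_I^{\ge1}$. The gluing description of $Y_S$ then identifies $R\Gamma(Y_S,\cO^+/p)$ with $\cK^{\ge0}/\cK^{\ge1}$, up to almost isomorphism. It suffices to prove that the map
\begin{equation}\label{claim}
\{c\in C^\flat:v(c)\ge w\}\longrightarrow\cK^{\ge w},\qquad c\mapsto1\otimes c,
\end{equation}
is a quasi-isomorphism for every $w$.

\emph{Step 3: the computation.} Write $C^\flat$ as the filtered union of its finite dimensional $\F_q$-subspaces. By \eqref{gauss}, the map \eqref{claim} is a filtered colimit of direct sums of the analogous maps in which $C^\flat$ is replaced by a line $\F_qc$. Put $a=w-v(c)$. The source is then $\F_qc$ if $a\le0$, and $0$ if $a>0$. The target is
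\[
\{l\in L:\min(v(l),qv(l))\ge a\}\xrightarrow{\ l\mapsto l^q-l\ }\{l\in L:v(l)\ge a\}.
\]
If $a>0$, both terms are $\{v\ge a\}$, and the map has the inverse $l\mapsto-\sum_{n\ge0}l^{q^n}$. If $a\le0$, the first term is $\{v\ge a/q\}$. It contains every root of $l^q-l=l'$ with $v(l')\ge a$. So the map is surjective with kernel $\F_q$. This proves the first assertion.

By derived $t$-adic completeness, $\cO_{C^\flat}\to R\Gamma_v(Y_S,\cO^{\flat+})$ is an almost isomorphism. As $Y_S$ is qcqs, $R\Gamma_v(Y_S,\cO^\flat)=C^\flat$. The Artin--Schreier sequence gives the second assertion.
\end{proof}

\subsection{Maps from the Fargues--Fontaine curve to a projective variety}

For a projective variety $Z$ over $\Q_p$, let $\Map(Z)$ be the v-sheaf over $\F_q$ which sends $S$ to the set of maps $\cX_S\to Z$ over $\Q_p$.

\begin{pro}\label{maps}
Let $Q\subset\Map(Z)$ be open and closed, and let $\cG$ be an $\F$-local system of rank one on $Q$. Then $Q_C=Q\times_{\F_q}\Spd C$ is a space, $(Q_C,\cG)$ satisfies \textup{(PC)}, and its constituents are trivial.
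\end{pro}

\begin{proof}
Embed $Z$ in $\PP^{N-1}_{\Q_p}$. For $m\ge0$, put
\[
S_m=\BC(\cO(m))^N\setminus\{0\},\qquad\PP_m=S_m/\underline{\Q_p^\times}.
\]
The v-sheaf $\PP_m$ classifies line bundles $\cN$ of degree $-m$ on $\cX_S$, with a map $u:\cN\to\cO^N$ which is nonzero over each geometric point of $S$. Its base change $\PP_{m,C}$ is a proper spatial diamond \cite[Prop.~II.2.16]{FS}.

A map $\cX_S\to Z$ of degree $m$ is a pair $(\cN,u)$ such that $u$ has no zero and satisfies the equations of $Z$. The first condition is open on $S$, since $|\cX_S|\to|S|$ is closed. The second is closed, since Banach--Colmez spaces are separated. At a point $\Spa(L,L^+)$, neither depends on $L^+$. The degree is locally constant, so by Lemma~\ref{perm}(3) we may assume that $Q$ is locally closed in $\PP_m$. Then $Q_C$ is a subspace of $\PP_{m,C}$. The extension by zero $\overline\cG$ of $\cG$ to $\PP_m$ is overconvergent, and it suffices to treat $(\PP_{m,C},\overline\cG)$.

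If $m=0$, then $\PP_{m,C}$ is the product of a profinite set and $\Spd C$. Both assertions can be checked on stalks, where they hold because $\Spd k$ is simply connected.

Let $m\ge1$. By \cite[Prop.~II.3.7]{FS}, $S_m\times_{\F_q}\Spd k$ is a spatial diamond. It is a $\widehat\Z$-torsor over $S_m$, so $S_m$ is a spatial diamond \cite[Lemma~10.13, Prop.~11.24]{ECD}. Sections of $\cO(m)$ are functions on which the $p$-Frobenius of the base acts by $p^m$. So the $q$-Frobenius of $S_m$ is multiplication by $q^m$, and
\[
Y_{S_m}=S_{m,C}/q^{m\Z}\longrightarrow\PP_{m,C}
\]
is a torsor under the profinite group $\Delta=\Q_p^\times/q^{m\Z}$.

Let $\cG'$ be the pullback of $\overline\cG$ to $S_m$. The pullback of $\overline\cG$ to $Y_{S_m}$ and the sheaf $\tau^*\cG'$ are defined by two isomorphisms $\varphi^*\cG'\cong\cG'$. These differ by a locally constant $\F^\times$-valued function on the preimage of $Q$. Extending scalars from $\F_q$ to $\F_{q^n}$ does not change $Q_C$, and raises this function to the power $n$. So we may assume that the two sheaves agree.

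By Theorem~\ref{drinfeld}, $(Y_{S_m},\overline\cG)$ satisfies (PC), and $\Gamma_K$ acts trivially on its cohomology $H^*(S_m,\cG')$. We conclude by the Hochschild--Serre spectral sequences
\[
H^i\big(\Delta,H^j(Y_{S_m},-)\big)\Longrightarrow H^{i+j}(\PP_{m,C},-)
\]
for $\overline\cG$ and $\overline\cG\otimes\cO^+/p$. Indeed, the cohomology of discrete $\Delta$-modules commutes with $-\otimes_{\F_p}\cO_C/p$ and preserves almost isomorphisms.
\end{proof}

\section{Parabolic reductions and modifications}\label{s:red}

In this section $G$ is quasi-split and $b$ is basic. Fix a maximal torus $T$ of a Borel subgroup of $G$, with absolute Weyl group $W$, and take $\mu\in X_*(T)$. Parabolic subgroups $P$ are defined over $\Q_p$ and contain $T$. We write $M$ for the Levi factor of $P$ containing $T$, and $W_M$ for its Weyl group. A $P$-bundle $\cP$ induces an $M$-bundle $\cP_M$.

\subsection{Recollections on bundles}\label{ss:rec}

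Over a geometric point $\Spa(L,L^+)$, the $M$-bundles are classified by $B(M)$, independently of $L^+$. In a family, the Kottwitz invariant $\kappa$ is locally constant, and the locus where the class is $\le c$ is open \cite[\S III.2]{FS}. Each fibre of $\kappa$ is a countable poset in which every element has finitely many predecessors. Its minimum is its unique basic element. The next lemma is standard.

\begin{lemma}\label{HN}
\begin{enumerate}
\item Let $c\in B(M)$ be non-basic. There are a parabolic $P_1\subsetneq P$ and a class $c_1\in B(M_1)$ such that extension of the structure group identifies families of $P_1$-bundles whose $M_1$-bundle has constant class $c_1$ with families of $P$-bundles whose $M$-bundle has constant class $c$.
\item Families of $P$-bundles whose $M$-bundle has constant class $1$ are the same as $P(\Q_p)$-torsors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $M_1$ be the centralizer in $M$ of the dominant Newton point of $c$. Let $c_1\in B(M_1)$ be the basic class which maps to $c$ and has this Newton point \cite[\S6]{Kot}. Let $R\subset M$ be the parabolic with Levi $M_1$ whose nilpotent radical, twisted by $\cE_{c_1}$, has positive slopes.

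Over a geometric point, bundles with positive slopes have no $H^1$. So an $R$-bundle with Levi bundle $\cE_{c_1}$ is split. The induced $M$-bundle then has class $c$, and its reduction to $R$ is the one defined by the part of nonnegative slope of its adjoint bundle. A family of $M$-bundles of constant class $c$ is v-locally isomorphic to $\cE_c$ \cite[Prop.~III.5.3]{FS}, and so has exactly one such reduction. Take for $P_1$ the preimage of $R$ in $P$.

(2) The $M$-bundle is v-locally trivial \cite[Thm.~III.2.4]{FS}. Filter the unipotent radical of $P$ by vector groups, and use that $\BC(\cO)=\underline{\Q_p}$ and that $H^1(\cX_S,\cO)$ vanishes locally on $S$ \cite[Prop.~II.2.5]{FS}.
\end{proof}

\subsection{Transfer of reductions}

Let $S$ be over $\Spd K$ and let $\cE$ be a $G$-bundle on $\cX_S$. Since $\mu$ is minuscule, a modification $\cE'$ of $\cE$ of type $\mu$ is the same as a section of $\cE|_\infty\times^G\sF$ \cite[Prop.~19.4.2]{SW}. The $P$-orbits in $\sF$ are the orbits $O_\lambda$ of the points $\lambda(\xi)$, for $\lambda\in W_M\backslash W\mu$.

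Let $\cP$ be a reduction of $\cE$ to $P$. We say that $\cE'$ is \emph{in position $\lambda$} relative to $\cP$ if the corresponding section lies in $\cP|_\infty\times^PO_\lambda$. The position defines a finite stratification of $S$.

\begin{lemma}\label{transfer}
Suppose that $\cE'$ is in position $\lambda$ relative to $\cP$. Then there is a unique reduction $\cP'$ of $\cE'$ which agrees with $\cP$ away from $\infty$. Locally on $S$, it is obtained by regluing $\cP$ along $\lambda(\xi)$. Moreover, $\cE$ is in position $\lambda^{-1}$ relative to $\cP'$.
\end{lemma}

\begin{proof}
Uniqueness holds because $G/P$ is separated and $\infty$ is a Cartier divisor. So we may work locally on $S$. The group $P$ is smooth and the orbit map $P\to O_\lambda$ is smooth and surjective. Hence we can trivialize $\cP$ over $B_{\mathrm{dR}}^+$ in such a way that $\cE'$ corresponds to the point $\lambda(\xi)$. As $\lambda(\xi)\in P(B_{\mathrm{dR}})$, Beauville--Laszlo gluing produces $\cP'$. In the induced trivialization of $\cP'$, the bundle $\cE$ corresponds to $\lambda(\xi)^{-1}$.
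\end{proof}

The lemma applies equally to modifications of type $\mu^{-1}$, so the roles of $\cE$ and $\cE'$ are symmetric.

\subsection{The spaces of pairs}\label{ss:H}

We may assume that $b$ is decent \cite[Ch.~1]{RZ}. Thus $b\in G(\Q_q)$ and $(b\sigma)^s=(s\nu_b)(p)\sigma^s$ for some $q=p^s$, where $\Q_q$ is the unramified extension of degree $s$. Then $\cE_b$ is defined on $\cX_S$ for all $S$ over $\F_q$. Let $Q_P$ be the v-sheaf over $\F_q$ of reductions of $\cE_b$ to $P$. The following lemma is the only place where we use that $b$ is basic.

\begin{lemma}\label{basic}
There is a projective variety $Z_P$ over $\Q_p$ such that $Q_P=\Map(Z_P)$.
\end{lemma}

\begin{proof}
The element $(s\nu_b)(p)$ is central, so it acts trivially on $G/P$. Hence $b\sigma$ is a Galois descent datum on $(G/P)_{\Q_q}$, and defines a projective variety $Z_P$ over $\Q_p$. By construction of $\cE_b$, we have $\cE_b/P=Z_P\times\cX_S$. Reductions to $P$ are sections of this bundle.
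\end{proof}

\begin{defi}
Let $H_{P,\lambda}\subset\sF_C\times_CQ_{P,C}$ be the subspace of pairs $(x,\cP)$ such that $\cE_x$ is in position $\lambda$ relative to $\cP$. It carries the reduction $\cP'$ of $\cE_x$ given by Lemma~\ref{transfer}. For $c\in B(M)$, let $H_{P,\lambda}^c$ be the subspace on which $\cP'_M$ has class $c$.
\end{defi}

These spaces are defined over $K$, and $H^c_{G,\mu}=\sF^c_C$. By the symmetry in Lemma~\ref{transfer}, they have a second description:
\begin{equation}\label{second}
H_{P,\lambda}=\{(x,\cP'):\cP'\text{ a reduction of }\cE_x\text{ to }P,\ \cE_b\text{ in position }\lambda^{-1}\text{ relative to }\cP'\}.
\end{equation}

We now define the coefficients. Let $P_0$, $A$ and $\chi$ be as in Theorem~\ref{ps}, with $T\subset P_0$. Let $\cT$ be a family of $A$-bundles over a base over $k$. Its class $a\in B(A)$ is locally constant, and the isomorphisms from $\cE_a$ to $\cT$ form an $A(\Q_p)$-torsor \cite[Thm.~III.4.5]{FS}. Pushing out along $\chi$ gives a local system $\cL_\chi(\cT)$ of rank one. Up to isomorphism, it is multiplicative in $\cT$.

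For $\lambda\in X_*(T)$, let $\cN_\lambda$ be the modification of the trivial $A$-bundle whose type is the image of $\lambda$ in $X_*(A)$. It is defined over $\Spd K$. So $\cL_\chi(\cN_\lambda)$ is a character of $\Gamma_K$, which we call $\chi_\lambda$.

For $P\subset P_0$, we equip $H_{P,\lambda}$ and its subspaces with the local system $\cL_\chi=\cL_\chi(\cP'_A)$, where $\cP'_A$ is induced along $P\to P_0\to A$.

\begin{pro}\label{refine}
Let $P\subset P_0$, let $c\in B(M)$ be non-basic, and let $(P_1,c_1)$ be as in Lemma~\ref{HN}. Then $H^c_{P,\lambda}$ has a finite stratification whose strata are isomorphic to the spaces $H^{c_1}_{P_1,\lambda_1}$, for $\lambda_1\in W_{M_1}\backslash W_M\lambda$. The isomorphisms are defined over $K$ and respect $\cL_\chi$.
\end{pro}

\begin{proof}
We use the description \eqref{second}. By Lemma~\ref{HN}(1), giving a reduction $\cP'$ of $\cE_x$ with Levi class $c$ is the same as giving a reduction $\cP_1'$ to $P_1$ with Levi class $c_1$. The two induce the same $A$-bundle. The $P$-orbit indexed by $\lambda^{-1}$ is the disjoint union of the $P_1$-orbits indexed by the $\lambda_1^{-1}$. So it suffices to stratify by the position of $\cE_b$ relative to $\cP_1'$.
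\end{proof}

\section{Primitive comparison with compact support for Newton strata}\label{s:proof}

\subsection{The induction}

We keep the notation of Section~\ref{s:red}. Good now means $\Sigma$-good for the sheaf $\cL_\chi$, with
\[
\Sigma=\{\chi_\lambda(-l):\lambda\in W\mu,\ 0\le l\le d\}.
\]

\begin{thm}\label{induction}
For all $P\subset P_0$, all $\lambda\in W\mu$ and all $c\in B(M)$, the space $H^c_{P,\lambda}$ is good.
\end{thm}

We first treat the space with no condition on the Levi bundle.

\begin{lemma}\label{total}
The space $H_{P,\lambda}$ is good.
\end{lemma}

\begin{proof}
For $a\in B(A)$, let $Q^a\subset Q_P$ be the open and closed locus where $\cP_A$ has class $a$. It is defined over $\F_q$, because $\sigma$ acts trivially on $B(A)$. By Lemma~\ref{perm}(3), it suffices to treat the part of $H_{P,\lambda}$ lying over $X=Q^a_C$.

After enlarging $q$, the class $a$ has a decent representative in $A(\Q_q)$. Then $\cG=\cL_\chi(\cP_A)$ is defined on $Q^a$ over $\F_q$. By Lemma~\ref{basic} and Proposition~\ref{maps}, the pair $(X,\cG)$ satisfies (PC) and has trivial constituents.

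The fibre of $\cE_b$ at $\infty$ is canonically trivial. So the fibre of $\cP$ at $\infty$ defines a map $e:X\to G/P$ over $K$, and the part of $H_{P,\lambda}$ over $X$ is $X_{O_\lambda}$. By Lemma~\ref{transfer} we have $\cP'_A\cong\cP_A\otimes\cN_\lambda$, hence $\cL_\chi\cong\cG\otimes\chi_\lambda$. We conclude by Lemma~\ref{schubert}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{induction}]
We argue by induction on $\dim P$. If $c$ is not basic, the result follows from Proposition~\ref{refine}, the induction hypothesis and Lemma~\ref{perm}(1). This case does not occur when $P$ is a Borel subgroup.

Let $c$ be basic, and let $H\subset H_{P,\lambda}$ be the open and closed subspace where $\cP'_M$ has Kottwitz invariant $\kappa(c)$. It is good by Lemmas~\ref{total} and \ref{perm}(3). The subspace $H^c_{P,\lambda}$ is open in $H$. Let $Z$ be its complement.

For a finite, downward closed subset $\Theta$ of the fibre of $\kappa$ containing $c$, let $Z_\Theta\subset Z$ be the open subspace where the class of $\cP'_M$ lies in $\Theta$. It has a finite stratification by the spaces $H^{c'}_{P,\lambda}$ with $c'\in\Theta\setminus\{c\}$. These classes are not basic, so $Z_\Theta$ is good by the first case. By \ref{ss:rec}, $Z$ is the filtered union of the $Z_\Theta$, so it is good. Hence $H^c_{P,\lambda}=H\setminus Z$ is good.
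\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{duality}}\label{ss:main}

If $G$ is quasi-split, Theorem~\ref{main} is Theorem~\ref{induction} for $P=P_0=G$, $\F=\F_p$ and $\chi=1$.

In general, the Kottwitz invariant of $\cE_x$ is constant on $\sF$, and a class in $B(G)$ is determined by its Kottwitz invariant and its image in $B(G_{\mathrm{ad}})$. So $G$ and $G_{\mathrm{ad}}$ define the same stratification of $\sF$, and we may assume that $G$ is adjoint. The quasi-split inner form $G^*$ of $G$ is then the $\sigma$-centralizer of a basic element. Twisting by this element gives an isomorphism $\Bun_G\cong\Bun_{G^*}$ over $k$ \cite[\S III.4.1]{FS}. It preserves basic classes and modifications of type $\mu$, so it identifies the Newton strata for $G$ with those for $G^*$, over $K$. This proves Theorem~\ref{main}.

Since $\sF$ is quasicompact, only finitely many strata are nonempty. So an open union of strata satisfies (PC), by Lemma~\ref{perm}(1). It is a smooth partially proper rigid variety, and (PD) gives Corollary~\ref{duality}. Equivariance follows from \cite[Rk.~2.4.3 and Thm.~5.2.3]{PY}. \qed

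\subsection{Proof of Theorem~\ref{ps}}\label{ss:ps}

Recall that $\cM$ classifies points $x$ together with a trivialization of $\cE_x$. Consider the map
\[
h:X=\cM_C/P_0(\Q_p)\longrightarrow\sF^a_C.
\]
Pro-\'etale locally on the target, it is the projection from the product with the profinite set $G(\Q_p)/P_0(\Q_p)$. So $h$ is proper and quasi-pro-\'etale, and $X$ is a space. The character $\chi$ of $P_0(\Q_p)$ defines a local system $\cL_\chi$ on $X$, and computing stalks gives
\[
Rh_*\cL_\chi=\cL_\pi,\qquad Rh_*(\cL_\chi\otimes\cO^+/p)=\cL_\pi\otimes\cO^+/p.
\]
By Lemma~\ref{support}(3), it suffices to show that $(X,\cL_\chi)$ is good.

By Lemma~\ref{HN}(2), $X$ classifies pairs $(x,\cP')$, where $\cP'$ is a reduction of $\cE_x$ to $P_0$ whose Levi bundle has class $1$. Under this identification, $\cL_\chi=\cL_\chi(\cP'_A)$. Stratify $X$ by the position of $\cE_b$ relative to $\cP'$. By \eqref{second}, the strata are the spaces $H^1_{P_0,\lambda}$, which are good by Theorem~\ref{induction}. \qed

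\begin{rk}
The functor $\pi\mapsto\cL_\pi$ is exact. So (PC) and (PD) also hold for every $\pi$ with a finite resolution by sums of representations as in Theorem~\ref{ps}. The generalized Steinberg representations have such resolutions, see \cite{CDHN}.
\end{rk}

\section{Two examples}\label{s:ex}

Let $G=\GL_5$, let $\mu=(1,1,0,0,0)$, and let $\cE_b$ have degree $2$. Then $\sF$ is the Grassmannian of $3$-planes $x\subset\cE_b|_\infty$, and $\cE_x$ is the sheaf of sections of $\cE_b$ whose value at $\infty$ lies in $x$. It has degree $0$ and contains $\cE_b(-1)$. In both examples $\cE_b$ has positive slopes, so $\cE_x$ has no quotient of slope $\le-1$. In particular, its maximal destabilizing subbundle is never $\cO(1/4)$.

We use that $\BC(\cO(1/h))=\Spd k[\![u^{1/p^\infty}]\!]$ is the universal cover of the one-dimensional formal group of height $h$, and that the automorphisms of $\cO(1/h)$ are the self-quasi-isogenies of this group \cite{SW13}.

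\subsection{A basic example}

\begin{pro}\label{ex1}
If $\cE_b=\cO(2/5)$, then $\sF^{wa}=\sF$ and $H^2_c(\sF^a_C,\F_p)$ is infinite dimensional.
\end{pro}

\begin{proof}
The isocrystal is simple, so $\sF^{wa}=\sF$. Let $Z=\sF_C\setminus\sF^a_C$. As $H^1(\sF_C,\F_p)=0$, it suffices to show that $H^1(Z,\F_p)$ is infinite.

\emph{Step 1: the space $Z$.} For $x\in Z$, the maximal destabilizing subbundle of $\cE_x$ has rank $\le4$ and slope in $(0,2/5]$. So it is $\cO(1/3)$, and $\cE_x\cong\cO(1/3)\oplus\cO(-1/2)$. Conversely, let $f:\cO(1/3)\to\cO(2/5)$ be nonzero. Its image and the saturation of its image have rank $\le3$ and slope in $[1/3,2/5]$, hence rank $3$ and degree $1$. So $f$ is the inclusion of a subbundle, and its fibre at $\infty$ is the only $x$ for which $f$ factors through $\cE_x$.

Harder--Narasimhan filtrations exist in families with constant polygon \cite[Thm.~II.2.19]{FS}, and $\mathcal{H}om(\cO(1/3),\cO(2/5))\cong\cO(1/15)$. Therefore
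\[
Z=\big(\BC(\cO(1/15))\setminus\{0\}\big)_C/D^\times,
\]
where $D$ is a division algebra of dimension $9$ over $\Q_p$, acting through the endomorphisms of $\cO(1/15)$. Let $q=p^{15}$, and use the Honda formal group law, for which $[p](u)=u^q$. Its endomorphisms are defined over $\F_q$, and $u\mapsto u^p$ is a uniformizer of its endomorphism ring. We obtain $Z=Y_S/\Delta$, with $S=\Spd\F_q(\!(u^{1/p^\infty})\!)$ and $\Delta=D^\times/p^\Z$.

\emph{Step 2: reduction to polar parts.} Let $F$ be the absolute $p$-Frobenius and put $E=\F_q(\!(u)\!)$. By Theorem~\ref{drinfeld}, $H^1(Y_S,\F_p)=E/(F-1)E$. An element $g\in D^\times$ multiplies the $u$-adic valuation by some power $p^n$. Replacing $g$ by $F^{-n}g$ does not change its action on cohomology, and defines an isometric action of $\Delta$ on $E$.

Let $V=E/\F_q[\![u]\!]$. The map $E/(F-1)E\to V/(F-1)V$ is surjective with finite kernel. The compact $p$-adic Lie group $\Delta$ has finite cohomology groups with finite coefficients. By Hochschild--Serre, it suffices to show that $(V/(F-1)V)^\Delta$ is infinite. Since $F-1$ is injective on $V$, this group contains $V^\Delta/(F-1)V^\Delta$.

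\emph{Step 3: counting invariants.} Let $\delta(n)$ be the $\F_p$-dimension of the space of elements of $V^\Delta$ with pole order $\le n$. The operator $F-1$ multiplies pole orders by $p$, so
\[
\delta(pn)-\delta(n)\le\dim V^\Delta/(F-1)V^\Delta.
\]
If the right side were finite, we would have $\delta(q^j)=O(j)$.

The normal subgroup $\Delta_j=1+p^j\cO_D$ of $\Delta$ has index $N_j\le3p^{9j}$, and its elements satisfy $g(u)\equiv u\bmod u^{q^j}$. So $\Delta/\Delta_j$ acts on $E^\times/(1+u^{q^j-1}\F_q[\![u]\!])$. Let $y\in E^\times$ represent the norm of $u^{-1}$ for this action. It has pole order $N_j$, and $y^a$ defines an element of $V^\Delta$ whenever $0<aN_j<q^j$. These elements have distinct pole orders. Hence $\delta(q^j)\ge q^j/N_j-1\ge p^{6j}/3-1$, which is not $O(j)$.
\end{proof}

\subsection{A non-basic example}

\begin{pro}\label{ex2}
If $\cE_b=\cO(1/2)\oplus\cO(1/3)$, then $(\sF^a_C,\F_p)$ does not satisfy \textup{(PC)}.
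\end{pro}

\begin{proof}
A subsheaf of $\cE_b$ of rank $\le4$ has degree $\le1$ and slope $\le1/2$. So for $x\notin\sF^a$, the maximal destabilizing subbundle of $\cE_x$ is $\cO(1/2)$ or $\cO(1/3)$.

The first case occurs exactly when $x$ contains the fibre of the summand $\cO(1/2)$. This defines a subvariety $\PP^2\subset\sF$. In the second case, the subbundle cannot embed in $\cO(1/2)$, so it maps isomorphically to the summand $\cO(1/3)$. It is thus the graph of a map $f:\cO(1/3)\to\cO(1/2)$, and $x$ is the fibre of this graph. Conversely, every $f$ gives a point $x$ with $\cE_x\cong\cO(1/3)\oplus\cO(-1/2)$. As before, this identifies the corresponding Newton stratum with $B=\BC(\cO(1/6))_C$, the perfectoid open unit disc over $C^\flat$.

The spaces $\sF_C$ and $\PP^2_C$ satisfy (PC). By Lemma~\ref{perm}(1), it remains to show that $B$ does not. Embed $B$ in the perfection of $\PP^1_{C^\flat}$. The latter satisfies (PC): its $\cO^+/p$-cohomology is almost $\cO_C/p$ by the usual \v{C}ech computation, and its $\F_p$-cohomology is then $\F_p$, as at the end of the proof of Proposition~\ref{twopoints}.

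The complement of $B$ is the closure of the disc $\{|u|\ge1\}$. It is an affinoid perfectoid space with ring of functions $R=C^\flat\langle u^{-1/p^\infty}\rangle$. Its $H^1$ with coefficients in $\cO^+/p$ is almost zero. Its $H^1$ with coefficients in $\F_p$ is $R/(F-1)R$, in which the class of $u^{-1}$ is nonzero. So the complement does not satisfy (PC), and neither does $B$.
\end{proof}

\end{document}
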